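# The Ekedahl–Shepherd-Barron–Taylor conjecture in equal characteristic zero

Claude

*Autonomous unpublished manuscript*

## Introduction

Whether a differential equation has only algebraic solutions is expected to be an arithmetic matter. For linear equations this is Grothendieck's conjecture on $p$-curvatures [Kat72]. For non-linear equations it is Conjecture F of Ekedahl, Shepherd-Barron and Taylor [ESBT99] (see also [Bos01]). Each conjecture has a counterpart in equal characteristic zero, where reduction modulo primes is replaced by specialization of parameters. The linear counterpart was proved by André [And04] and Hrushovski [Hru02]. In this paper we prove the non-linear one, in every dimension and with no assumption on the singularities.

Consider a system depending on parameters $a=(a_1,\dots,a_m)$:
$$
\frac{dy}{dx}=\frac{P(a,x,y)}{Q(a,x,y)},\qquad P\in\overline{\mathbb Q}[a,x,y]^\nu,\quad 0\neq Q\in\overline{\mathbb Q}[a,x,y],\tag{1}
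$$
where $y=(y_1,\dots,y_\nu)$. By a solution we mean a holomorphic germ along which $Q$ is not identically zero. For such systems our main result reads as follows.

**Theorem 1.** *Suppose that, for every $a$ in a non-empty Zariski open subset of $\overline{\mathbb Q}^m$, all solutions of (1) are algebraic. Then the same holds for every $a\in\mathbb C^m$, and the degrees of the solutions are bounded independently of $a$.*

The difficulty is that $\overline{\mathbb Q}$ is countable, so no Baire argument bounds the degrees. If $(\alpha_i)$ enumerates $\overline{\mathbb Q}$, the transcendental series $\sum_n(a-\alpha_1)\cdots(a-\alpha_n)x^n$ becomes a polynomial at every algebraic $a$. Thus the differential equation is essential. Nor can one replace the open set by a Zariski dense set, as $xy'=ay$ shows.

### Description of the main results

A foliation is *algebraically integrable* if it has as many independent rational first integrals as its codimension. Equivalently, all its leaves are algebraic.

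**Theorem 2.** *Let $k$ be a field of characteristic zero, $S$ an integral $k$-variety, $X\to S$ a smooth morphism and $\mathcal F\subset T_{X/S}$ an involutive subbundle. If $\mathcal F_s$ is algebraically integrable for every closed point $s$ of a dense open subset of $S$, then so is the foliation on the generic fibre.*

Since $X\to S$ need not be proper, the theorem covers foliations with arbitrary singularities.

Conjecture F concerns a foliation over $k$ with a model over a finitely generated subring $R\subset k$. It predicts algebraic integrability when the reductions at all closed points of a dense open subset of $\operatorname{Spec}R$ are closed under $p$-th powers. We do not prove this mixed characteristic statement, but we obtain the following reduction.

**Theorem 3.** *If Conjecture F holds over number fields, then it holds over every field of characteristic zero.*

Over a curve we prove more than Theorem 2.

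**Theorem 4.** *Let $S$ be a smooth connected curve over $\overline{\mathbb Q}$, let $X\to S$ be smooth and let $\mathcal F\subset T_{X/S}$ be an involutive subbundle which is not algebraically integrable. For almost all primes $p$ and every embedding $\overline{\mathbb Q}\subset\mathbb C_p$, some non-empty open subset of $S(\mathbb C_p)$ contains no $s\in S(\overline{\mathbb Q})$ with $\mathcal F_s$ algebraically integrable.*

The archimedean analogue is false. In the pencils of Lins Neto [Lin02], the algebraically integrable members form a countable dense subset of $\mathbb P^1(\mathbb C)$.

Everything reduces to foliations of rank one over a curve. Part 1 fixes the notation. In Part 2 we bound the Puiseux exponents of the leaves in the integrable fibres whose parameter has large degree over $\mathbb Q$. It follows that one sequence of blow-ups of the family separates the general leaves from the singularities in all these fibres. In Part 3 we compare such a fibre with the fibres congruent to it modulo $p^2$. A theorem of Maulik and Poonen and a $p$-adic stability theorem show that most integrable fibres among them have leaves of one fixed degree. Part 4 deduces the theorems above.

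# Part 1. Preliminaries

## 1. Generalities on foliations

### 1.1. Basic definitions

Base fields have characteristic zero, and we fix $\overline{\mathbb Q}\subset\mathbb C$. A *foliation* of rank $r$ on a smooth $k$-variety $X$ is an involutive subbundle $\mathcal F\subset T_X$ of rank $r$. A *first integral* is a function killed by $\mathcal F$. A subvariety is *invariant* if its ideal is stable under $\mathcal F$.

**Definition 1.1.** We say that $\mathcal F$ is *algebraically integrable*, or just *integrable*, if on each irreducible component $X'$ of $X$ the field of rational first integrals has transcendence degree $\dim X'-r$ over $k$.

This property is birational, so it makes sense for singular foliations. It is insensitive to extension of $k$. A foliation tangent to the fibres of a smooth morphism to an integral variety is integrable if and only if its restriction to the generic fibre is.

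A holomorphic germ on a complex variety is called *Nash* if it is algebraic over the function field. Nash germs are stable under derivation, composition and local inversion.

**Lemma 1.2.** *Let $k=\mathbb C$. The following statements are equivalent.*

1. *$\mathcal F$ is integrable.*
2. *If $x\in X$ and regular functions $t=(t_1,\dots,t_r)$ restrict to local coordinates on the leaf through $x$, there are Nash first integrals $c=(c_j)$ such that $(t,c)$ is a system of local coordinates at $x$.*
3. *Every leaf is algebraic, that is, has Zariski closure of dimension $r$.*
4. *The leaves through the points of a dense Zariski open set are algebraic.*

*Proof.* We may assume that $X$ is irreducible. Suppose (1), and let $L$ be the field of first integrals. Complete $t$ to local coordinates $(t,y)$ by regular functions. Let $T$ be the component of $\{t=t(x)\}$ through $x$. The Frobenius theorem gives holomorphic first integrals $c_j$ equal to $y_j$ on $T$.

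Near $x$, each element of $L$ is a meromorphic function of $c$. Hence restriction embeds $L$ in $\mathbb C(T)$. The transcendence degrees agree, so $y_j|_T$ is algebraic over the image. The resulting relation between functions of $c$ shows that $c_j$ is algebraic over $L$. This proves (2).

The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear. The implication (4)$\Rightarrow$(1) is classical [GM89, Bon06]. ∎

By (3), over any base field, *the restriction of an integrable foliation to a smooth locally closed invariant subvariety is integrable*.

### 1.2. Families over a curve

Until the end of §5, $k\subset\overline{\mathbb Q}$ is a number field.

**Definition 1.3.** A *family* consists of:

- a smooth affine geometrically connected curve $S$ over $k$;
- a smooth projective morphism $\pi:Y\to S$ with geometrically connected fibres of dimension $n$;
- a saturated invertible subsheaf $\mathcal F\subset T_{Y/S}$ such that the zero locus $\Sigma$ of $\mathcal F\to T_{Y/S}$ has codimension at least $2$ in every fibre.

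We denote by $I\subset S(\overline{\mathbb Q})$ the set of $s$ for which $\mathcal F_s$ is integrable. The *degree* of $s$ is $[k(s):k]$.

An *invariant curve* of $Y$ will always be irreducible, closed and not contained in $\Sigma$. At most one such curve passes through a point outside $\Sigma$, and it is smooth there.

A projective birational morphism from a smooth variety to $Y$ gives a new family after shrinking $S$. We call it a *modification*. We shall also extend $k$ and replace $S$ by a finite étale cover. These operations replace $I$ by its preimage and do not affect the integrability of $\mathcal F$.

**Lemma 1.4.** *Let $V$ be a finite dimensional $k$-vector space of sections of a vector bundle on $S$. The zeros of the non-zero elements of $V$ have bounded degree.*

*Proof.* Trivialize the bundle outside a finite set. The coordinates of the elements of $V$ are rational functions over $k$ whose polar divisors on the completion of $S$ are bounded. Those which are not zero have zero divisors of bounded degree. ∎

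# Part 2. Fibres with complete leaves

## 2. Exponents of Puiseux solutions

Let $\mathcal P=\bigcup_m\mathbb C((t^{1/m}))$, with its valuation $\operatorname{ord}$ and its derivation $\vartheta=t\,d/dt$. This field is algebraically closed, and its field of constants is $\mathbb C$. We keep the curve $S$ and the set $I$ of a given family.

**Definition 2.1.** A *system* is a smooth affine $S$-scheme $Z$ with an $\mathcal O(S)$-linear derivation $D$ of $\mathcal O(Z)$ and a unit $t$ satisfying $Dt=t$, such that the foliation spanned by $D$ on $Z_s$ is integrable for all $s\in I$.

A *branch above $s\in I$* is a homomorphism $\gamma:\mathcal O(Z)\to\mathcal P$ which extends $s:\mathcal O(S)\to\overline{\mathbb Q}$ and satisfies $\gamma(t)=t$ and $\gamma\circ D=\vartheta\circ\gamma$.

**Proposition 2.2.** *Let $Z$ be a system and $f\in\mathcal O(Z)$. There exist an integer $d$ and a finite set $E\subset\mathbb Q$ such that $\operatorname{ord}\gamma(f)\in E\cup\{\infty\}$ for every branch $\gamma$ above a point of degree at least $d$.*

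**Example 2.3.** The proof rules out two ways in which an exponent can vary. For $Dy=\lambda(s)y$, with $\lambda$ non-constant, the exponent is rational only at points of bounded degree. For $Dy=uy$, $Du=0$, it depends on the leaf, and differentiating $t^u$ with respect to $u$ produces a logarithm in the variational equation. The use of variational equations to obstruct integrability is classical [Zig82].

*Proof of Proposition 2.2.* Suppose the statement is false. Then there are branches $\gamma_i$ above points $s_i$ of degree tending to infinity, such that the $\lambda_i=\operatorname{ord}\gamma_i(f)$ are pairwise distinct rational numbers.

Every sequence of points of a noetherian scheme has a subsequence which is *generic* in some irreducible closed subset $W$. This means that it lies in $W$ and that each proper closed subset of $W$ contains only finitely many of its terms. Indeed, take $W$ minimal among the closed subsets containing infinitely many terms.

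*Step 0. Choice of an invariant subvariety.* Apply this remark to the prime ideals $\ker\gamma_i$. The resulting subvariety $W\subset Z$ is invariant and dominates $S$. Replace it by an affine open subset which is smooth over $S$ and on which $f$ is invertible, discarding finitely many $i$. By §1.1, $W$ is a system. After passing to a subsequence, and replacing $f$ by $1/f$ if necessary, we have $\lambda_i>0$.

The Lie derivative along $D$ acts on $\Omega^1_{W/S}$. Put $\omega=df/f$ and $h=Df/f$, so that $D^j\omega=d(D^{j-1}h)$ for $j\ge1$. Let
$$
\sum_{j=0}^r a_jD^j\omega=0,\qquad a_j\in k(W),\quad a_r=1,\tag{2}
$$
be the relation of least order, and set $a_j=0$ for $j>r$. After shrinking $W$, the $a_j$ are regular and $\omega,\dots,D^{r-1}\omega$ are independent at every point.

*Step 1. The differential module $M_i=\Omega^1_{W/S}\otimes_{\gamma_i}\mathcal P$ has a horizontal basis.* Extend $\gamma_i$ linearly to the coordinate ring of the complex fibre $W_{s_i}$. Its kernel defines an irreducible invariant subvariety $\Lambda$. The differential field $\mathbb C(\Lambda)$ embeds in $\mathcal P$, so it contains no non-constant first integral. The foliation on the smooth locus of $\Lambda$ is integrable, hence $\Lambda$ is a curve.

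At a point of $\Lambda$, take Nash coordinates $(t,c)$ as in Lemma 1.2. The forms $dt/t$ and $dc_j$ are horizontal. They give a horizontal basis of $\Omega^1_{W_{s_i}}|_\Lambda$ over a finite extension of $\mathbb C(\Lambda)$, and this extension embeds in $\mathcal P$ over $\mathbb C(\Lambda)$.

*Step 2. The indicial polynomial has simple roots.* Let $V\subset\mathcal P$ be the $\mathbb C$-span of the coordinates of $\omega$ in a horizontal basis of $M_i$. A differential operator over $\mathcal P$ kills $\omega$ if and only if it kills $V$. By the independence arranged in Step 0, we have $\dim V=r$.

Choose a basis $v_1,\dots,v_r$ of $V$ with pairwise distinct orders $e_1,\dots,e_r$. The series $\vartheta^jv_l/v_l$ equals $e_l^j$ plus terms of positive order. Consequently the linear system
$$
\sum_{j<r}\gamma_i(a_j)\frac{\vartheta^jv_l}{v_l}=-\frac{\vartheta^rv_l}{v_l}\qquad(1\le l\le r)
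$$
reduces to an invertible Vandermonde system. Therefore $\operatorname{ord}\gamma_i(a_j)\ge0$. Writing $\chi_i(g)$ for the constant term of $\gamma_i(g)$, we get
$$
\sum_j\chi_i(a_j)X^j=\prod_{l=1}^r(X-e_l).
$$
In particular, $\chi_i(a_0)$ and $\chi_i(a_1)$ are not both zero.

*Step 3. The exponent is transcendental over $k(S)$.* Let $A\subset k(W)$ be the $\mathcal O(S)$-algebra generated by $f$, by $h,Dh,\dots,D^rh$ and by the $a_j$. Each $\chi_i:A\to\mathbb C$ is a homomorphism, and
$$
\chi_i(f)=0,\qquad\chi_i(h)=\lambda_i,\qquad\chi_i(D^jh)=0\quad(1\le j\le r).
$$
Pass to a subsequence such that the $\ker\chi_i$ are generic in $\operatorname{Spec}A/\mathfrak q$, for a prime ideal $\mathfrak q$. Then $\mathfrak q$ contains $f,Dh,\dots,D^rh$. By Step 2, it does not contain both $a_0$ and $a_1$.

We claim that the map $\mathcal O(S)[X]\to A/\mathfrak q$, $X\mapsto h$, is injective. Suppose that $\sum b_jX^j\neq0$ is in its kernel. Then the function $\sum\lambda_i^jb_j$ vanishes at $s_i$. For almost all $i$ it is a non-zero element of the $k$-span of the $b_j$, because the $\lambda_i$ are distinct and rational. This contradicts Lemma 1.4.

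*Step 4. A double root.* Put $F=k(S)$. The local domain $A_{\mathfrak q}$ is essentially of finite type over $F$, and it is not a field since $f\in\mathfrak q$. Blowing up its maximal ideal and normalizing gives a divisorial valuation dominating it. Extend this to a divisorial valuation $w$ of $k(W)/F$, with ring $R$, uniformizer $\varpi$ and residue field $\kappa$. By Step 3, the residue $\bar h\in\kappa$ is transcendental over $F$.

The module $\Omega=\Omega^1_{R/F}+R\,d\varpi/\varpi$ contains $dg/g$ for all $g\neq0$. There is an exact sequence
$$
0\longrightarrow\Omega^1_{\kappa/F}\longrightarrow\Omega/\varpi\Omega\xrightarrow{\ \mathrm{res}\ }\kappa\longrightarrow0,\qquad\mathrm{res}(dg/g)=w(g).
$$
If $g\in\varpi R$, then $dg\in\varpi\Omega$. This applies to $Dh,\dots,D^rh$, so (2) reduces to
$$
\bar a_0\,\frac{df}{f}+\bar a_1\,d\bar h=0.
$$
Taking the residue gives $\bar a_0=0$, since $w(f)>0$. Then $\bar a_1=0$, since $d\bar h\ne0$. Thus $a_0,a_1\in\mathfrak q$, a contradiction. ∎

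## 3. Simultaneous elimination of base points

### 3.1. Horizontal places

Let $s\in I$, let $K=\overline{\mathbb Q}(Y_s)$ and let $L\subset K$ be the field of first integrals. Then $L$ is algebraically closed in $K$, and $K/L$ has transcendence degree one.

A *horizontal place* is a surjective valuation $w:K^\times\to\mathbb Z$ which is trivial on $L$. It is a divisorial valuation. Its *discrepancy* $a(w,Y_s)$ is the order at $w$ of an $n$-form which generates the canonical sheaf of $Y_s$ at the centre of $w$. The discrepancy is a non-negative integer, and it is zero exactly when the centre is a divisor.

**Lemma 3.1.** *Let $s\in I$.*

1. *A horizontal place of positive discrepancy has its centre in $\Sigma$.*
2. *If all horizontal places have discrepancy zero, there are a dense open set $U\subset Y_s\smallsetminus\Sigma$ and a smooth projective morphism $f:U\to B$, with connected fibres, such that $\mathcal F_s|_U=T_{U/B}$.*

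*Proof.* Spread out the smooth projective curve with function field $K/L$ to a smooth projective morphism $\mathcal C\to B$, where $B$ is smooth with function field $L$. Horizontal places correspond to prime divisors of $\mathcal C$ dominating $B$.

The birational map $g:\mathcal C\dashrightarrow Y_s$ is defined in codimension one, so it is a morphism after shrinking $B$. Shrinking further, we may assume that it maps the fibres of $\mathcal C\to B$ onto pairwise distinct invariant curves.

Suppose that $g$ contracts a prime divisor $E$ dominating $B$. We may assume that $E\to B$ is finite. Then each point of $g(E)$ lies on infinitely many invariant curves, so it belongs to $\Sigma$. This proves (1).

Under the assumption of (2), the ramification divisor of $g$ does not dominate $B$. After shrinking $B$, the morphism $g$ is étale and birational, hence an open immersion. Then $g^{-1}(\Sigma)$ has dimension at most $n-2$, and a last shrinking of $B$ removes it. ∎

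### 3.2. A bound for the discrepancies

**Proposition 3.2.** *There exist integers $d$ and $N$ such that $a(w,Y_s)\le N$ for every $s\in I$ of degree at least $d$ and every horizontal place $w$.*

*Proof.* Cover $Y$ by finitely many affine open sets $V$, each equipped with a generator $\theta$ of $\Omega^n_{V/S}$ and a non-zero function $t$ vanishing on $\Sigma\cap V$. By Lemma 3.1, it suffices to treat the places centred in $\Sigma\cap V$ for one such $V$. Increasing $d$ allows us to discard finitely many fibres, so we may assume that $t$ is not identically zero on $Y_s$. Put $m=w(t)>0$.

Let $\partial$ be a non-zero rational section of $\mathcal F$. If $\partial(t)=0$, then $t\in L^\times$ and no such place exists. Otherwise put $D=(t/\partial(t))\,\partial$. Choose a dense affine open set $Z\subset V$ on which $t$ is invertible and $D$ is regular. Then $Z$ is a system, and we may assume that $Z_s\neq\emptyset$.

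*Step 1. The branch attached to $w$.* The completion of $K$ at $w$ is a field of Laurent series over a finite extension of $L$. Embed that extension in $\mathbb C$ over $\overline{\mathbb Q}$, and take an $m$-th root of $t$ as uniformizer. We obtain an embedding
$$
\gamma:K\longrightarrow\mathbb C((t^{1/m})),\qquad\gamma(t)=t,\quad\gamma(L)\subset\mathbb C,\quad w=m\operatorname{ord}\circ\,\gamma .
$$
As $K$ is algebraic over $L(t)$, we have $\gamma\circ D=\vartheta\circ\gamma$. Thus $\gamma$ defines a branch of $Z$ above $s$.

*Step 2. The integer $m$ is bounded.* The morphism $(\pi,t):Z\to S\times\mathbb G_m$ is smooth. With the derivation $(D,D)$, the scheme $Z\times_{S\times\mathbb G_m}Z$ is a system: on a fibre above a point of $I$, the two factors supply $2n-2$ independent first integrals.

Let $y_1,\dots,y_l$ generate $\mathcal O(Z)$. Apply Proposition 2.2 to the functions $y_j\otimes1-1\otimes y_j$. Let $M$ be a common denominator for the resulting finite sets of orders.

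Let $\ell$ be a prime dividing $m$, and let $\ell^e$ be its exact power in $m$. Let $\sigma$ be the automorphism of $\mathbb C((t^{1/m}))$ which multiplies $t^{1/m}$ by a primitive $\ell$-th root of unity. The pair $(\gamma,\sigma\gamma)$ is a branch of the fibre product. Since $w$ is surjective, $\gamma(y_j)\neq\sigma\gamma(y_j)$ for some $j$. The difference has order $b/m$, with $b$ prime to $\ell$. If $s$ has large degree, it follows that $\ell^e$ divides $M$. Hence $m$ divides $M$.

*Step 3. The Jacobian has bounded order.* Let $c_1,\dots,c_{n-1}$ be a transcendence basis of $L$, and write
$$
\theta=J\,\frac{dt}{t}\wedge dc_1\wedge\dots\wedge dc_{n-1},\qquad J\in K^\times .
$$
The residues of the $c_j$ form a transcendence basis of the residue field of $w$. So the form multiplying $J$ has a simple pole at $w$, and
$$
a(w,Y_s)=w(J)-1=m\operatorname{ord}\gamma(J)-1.\tag{3}
$$

Define $g\in\mathcal O(Z)$ by $\mathrm{Lie}_D\theta=g\theta$. This function does not depend on $s$, and $DJ=gJ$. Extend $D$ to $Z\times\mathbb A^1$ by $Du=gu$, where $u$ is the new coordinate. This is a system, because $u/J$ is an additional first integral on each fibre above a point of $I$. Setting $u\mapsto\gamma(J)$ extends $\gamma$ to a branch of it. By Proposition 2.2, $\operatorname{ord}\gamma(J)$ is bounded when $s$ has large degree. We conclude by (3) and Step 2. ∎

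**Corollary 3.3.** *After a modification of the family, the conclusion of Lemma 3.1(2) holds for every $s\in I$ of sufficiently large degree.*

*Proof.* Take $d$ and $N$ as in Proposition 3.2. Put $Y^0=Y$. Let $Y^{j+1}$ be a resolution of the blow-up of $Y^j$ along the singular locus $\Sigma^j$ of its foliation. After shrinking $S$, the varieties $Y^0,\dots,Y^N$ define families, and the morphisms between their fibres are birational.

The preimage of $\Sigma^j_s$ in $Y^{j+1}_s$ is a contracted divisor. It therefore lies in the ramification divisor $R_j$ of $Y^{j+1}_s\to Y^j_s$. For a horizontal place $w$ we have
$$
a(w,Y^j_s)=a(w,Y^{j+1}_s)+w(R_j).
$$
Suppose that $a(w,Y^N_s)>0$. Then all these discrepancies are positive, so Lemma 3.1(1) gives $w(R_j)\ge1$ for every $j<N$. Hence $a(w,Y_s)>N$, which is impossible if $s$ has degree at least $d$. ∎

# Part 3. Reduction modulo $p^2$

## 4. A $p$-adic stability theorem

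Let $\mathfrak o$ be the ring of integers of $\mathbb C_p$. A bar denotes reduction modulo its maximal ideal, and vectors carry the maximum norm. We consider:

- a smooth projective $\mathfrak o$-scheme $\mathcal Y$ of relative dimension $n$, with a line bundle $\mathcal F$ and a morphism $\mathcal F\to T_{\mathcal Y/\mathfrak o}$;
- an open subscheme $\mathcal U\subset\mathcal Y\otimes\mathfrak o/p^2$ and a smooth projective morphism $f:\mathcal U\to\mathcal B$ with connected one-dimensional fibres, where $\mathcal B$ is étale over $\mathbb A^{n-1}_{\mathfrak o/p^2}$.

We assume that $\mathcal F|_{\mathcal U}$ maps isomorphically onto $T_{\mathcal U/\mathcal B}$.

**Proposition 4.1.** *Let $\Gamma\subset\mathcal Y_{\mathbb C_p}$ be an invariant curve whose reduction, as a cycle, is $m\bar C$ for a fibre $\bar C$ of $\bar f$. Then $m=1$.*

This is a $p$-adic counterpart of Reeb stability. As in the parallel transport of Deninger and Werner [DW05], we use that functions modulo a power of $p$ on a complete curve are constant. The last step is Minkowski's argument for the absence of torsion in congruence subgroups.

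**Lemma 4.2.** *Let $Q$ be a smooth connected projective curve over $\mathbb C_p$, covered by finitely many affinoid domains $Q_i$. Let $\varepsilon>0$, and let $g_i$ be vector valued analytic functions on $Q_i$ with $|g_i-g_j|\le\varepsilon$ on $Q_i\cap Q_j$. Then there is a constant vector $g$ such that $|g_i-g|\le\varepsilon$ for all $i$.*

*Proof.* We may assume that the $g_i$ are scalar and that one of them vanishes at a point $z$. Suppose that the maximum of the $|g_i|$ is $|b|>\varepsilon$. By Raynaud's theorem [BL93], $Q$ has a proper flat formal model in which the $Q_i$ come from open subsets and the $g_i/b$ are regular functions. Their reductions glue to a function on the reduced special fibre. This fibre is proper and connected, so the function is constant. But it vanishes at the reduction of $z$ without being identically zero, a contradiction. ∎

*Proof of Proposition 4.1.*

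*Step 1. Charts.* Cover $\bar C$ by finitely many affine open sets $\mathcal V_i\subset\mathcal Y$ whose reductions modulo $p^2$ lie in $\mathcal U$. On $\mathcal V_i$, choose a vector $y_i$ of $n-1$ functions lifting the coordinates of $\mathcal B$. After refining the cover, choose a function $x_i$ and a generator $\partial_i$ of $\mathcal F$ with $\partial_ix_i=1$. Then $(x_i,y_i)$ is étale along the special fibre, and
$$
\partial_iy_i\equiv0,\qquad y_i\equiv y_j\pmod{p^2}.\tag{4}
$$

For $z,z'\in\mathcal Y(\mathfrak o)$ with the same reduction, let $\delta(z,z')$ be the supremum of $|g(z)-g(z')|$ over the functions $g$ regular at that reduction. By Hensel's lemma, $\delta$ is the distance computed in the coordinates $(x_i,y_i)$.

Let $\Gamma_i$ be the affinoid of points of $\Gamma$ which reduce into $\mathcal V_i$. The foliation is non-singular along $\Gamma$, so $\Gamma$ is smooth and $x_i$ is étale on $\Gamma_i$. By (4) and Lemma 4.2, there is a constant vector $y$ such that
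$$
|y_i-y|\le|p^2|\quad\text{on }\Gamma_i.\tag{5}
$$

*Step 2. Pairs of neighbouring sheets.* Put
$$
P_i=\{(z,z')\in\Gamma_i\times\Gamma_i:\ \bar z=\bar z',\ x_i(z)=x_i(z')\}.
$$
We claim that the first projection $P_i\to\Gamma_i$ is finite étale of degree $m$.

Let $\mathfrak G_i$ be the $p$-adic completion of the closure of $\Gamma$ in $\mathcal V_i$. Its reduced special fibre is $\bar C_i=\bar C\cap\mathcal V_i$. As $x_i$ is étale on $\bar C_i$, the diagonal is open and closed in $\bar C_i\times_{\mathbb A^1}\bar C_i$. The corresponding part of $\mathfrak G_i\times_{\widehat{\mathbb A}^1}\mathfrak G_i$ is finite over $\mathfrak G_i$, because this is true on reduced special fibres. Its generic fibre is $P_i$, which is étale over $\Gamma_i$ because $x_i$ is étale on $\Gamma_i$.

To compute the degree, take $z$ with general reduction. The part of $\mathfrak G_i\cap\{x_i=x_i(z)\}$ supported at $\bar z$ is finite and flat over $\mathfrak o$, and its special fibre has length $m$. This proves the claim.

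*Step 3. Gluing.* For $|\tau|\le|p^2|$, the flow $\phi_i^\tau=\exp(\tau\partial_i)$ converges on the completion of $\mathcal V_i$ and preserves $\Gamma_i$. Since $|\tau^l/l!|\le|\tau|$ for $l\ge1$, we have by (4)
$$
x_i\circ\phi_i^\tau=x_i+\tau,\qquad|y_i\circ\phi_i^\tau-y_i|\le|p^2\tau|.\tag{6}
$$

Call the orbits of this flow *plaques*. They do not depend on the chart. Indeed, on the polydisc $\mathbb D(z)=\{z':\delta(z,z')\le|p^2|\}$, the $j$-plaques are the fibres of the analytic map
$$
z'\longmapsto z''=\phi_j^{\,x_j(z)-x_j(z')}(z').
$$
This map is killed by $\partial_j$, hence by $\partial_i$. So it is constant on each $i$-plaque, and we conclude by symmetry.

By (5), the fibre of $P_i$ over $z$ is in bijection with the set of plaques contained in $\Gamma\cap\mathbb D(z)$. Therefore the analytic maps $(z,z')\mapsto(z,z'')$ identify $P_i$ with $P_j$ over $\Gamma_i\cap\Gamma_j$, and they satisfy the cocycle condition. We obtain a finite étale cover $P\to\Gamma$ of degree $m$. By rigid GAGA, $P$ is a smooth projective curve. The diagonal is one of its components.

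*Step 4. The displacement is almost constant.* On $P_i$ put $u_i(z,z')=y_i(z')-y_i(z)$, so that $|u_i|=\delta(z,z')$. On an overlap,
$$
u_j-u_i=\bigl[y_j(z'')-y_j(z')\bigr]+\bigl[(y_j-y_i)(z')-(y_j-y_i)(z)\bigr].
$$
By (6) and (4), both brackets have norm at most $|p^2|\,\delta(z,z')$. Hence $|u_j-u_i|\le|p^2|\,|u_i|$.

Let $Q$ be a component of $P$ other than the diagonal, and let $r_Q>0$ be the maximum of the $|u_i|$ on $Q$. Lemma 4.2 gives a constant vector $u_Q$ with
$$
|u_i-u_Q|\le|p^2|\,r_Q\quad\text{on }Q\cap P_i.\tag{7}
$$
In particular $|u_Q|=r_Q$, and $|u_i|=r_Q$ at every point of $Q\cap P_i$.

*Step 5. Conclusion.* Suppose that $m>1$, and choose a non-diagonal component $Q$ with $r_Q$ minimal. It maps onto $\Gamma$. Starting from $z_0\in\Gamma_i$, we can therefore choose $z_1,\dots,z_p$ with $(z_{l-1},z_l)\in Q\cap P_i$. Then $(z_0,z_p)\in P_i$, and summing (7) gives
$$
|u_i(z_0,z_p)-p\,u_Q|\le|p^2|\,r_Q .
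$$
Hence $|u_i(z_0,z_p)|=|p|\,r_Q$. This number is non-zero and smaller than $r_Q$, which contradicts the choice of $Q$. ∎

## 5. One-parameter families of rank one

### 5.1. Statement of the result

**Theorem 5.1.** *Consider a family, in the sense of Definition 1.3, for which $\mathcal F$ is not integrable. For almost all $p$ and every embedding $\overline{\mathbb Q}\subset\mathbb C_p$, the set $I$ is not dense in $S(\mathbb C_p)$.*

We use the specialization maps of Néron–Severi groups in smooth proper families. They are injective when both fibres have characteristic zero [MP12, §3]. We also use the following theorem.

**Theorem 5.2** (Maulik–Poonen [MP12, Theorem 1.7]). *Let $\mathcal S$ be an irreducible separated scheme of finite type over the ring of integers of a finite extension of $\mathbb Q_p$, and let $\mathcal Y\to\mathcal S$ be smooth and proper. The set of $s\in\mathcal S(\mathfrak o)$ whose fibre over $\mathbb C_p$ has larger Picard number than the geometric generic fibre is nowhere dense in $\mathcal S(\mathfrak o)$.*

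### 5.2. Invariant divisors

After extending $k$, shrinking $S$ and passing to a finite étale cover, we can make two assumptions:

- there are line bundles $H_1,\dots,H_\rho$ on $Y$ whose classes form a basis of $\mathrm{NS}\otimes\mathbb Q$ of the geometric generic fibre;
- the sheaf $R^1\pi_*\mathcal F^\vee$ is locally free and commutes with base change.

**Lemma 5.3.** *Let $s_0\in S(\overline{\mathbb Q})$ and let $C_0\subset Y_{s_0}$ be an invariant curve disjoint from $\Sigma$. Let $s\in S(\overline{\mathbb Q})$ have sufficiently large degree, and suppose that $Y_s$ has Picard number $\rho$. Then the class of every invariant prime divisor $\Delta\subset Y_s$ has the form $\sum b_l[H_l]$, with $b_l\in\mathbb Q$ and $\sum b_l\,(H_l\cdot C_0)=0$.*

*Proof.* The $H_l$ restrict to a basis of $\mathrm{NS}(Y_s)\otimes\mathbb Q$, which gives the $b_l$. Let $\alpha_l$ be the section of $R^1\pi_*\mathcal F^\vee$ obtained from $c_1(H_l)\in H^1(Y,\Omega^1_{Y/S})$ through $\Omega^1_{Y/S}\to\mathcal F^\vee$.

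Let $g_i$ be local equations of $\Delta$. Invariance means that each $dg_i/g_i$ induces a regular section of $\mathcal F_s^\vee$. Hence $c_1(\Delta)$ maps to zero in $H^1(Y_s,\mathcal F_s^\vee)$, that is, $\sum b_l\alpha_l$ vanishes at $s$. By Lemma 1.4, it vanishes identically once the degree of $s$ exceeds a bound depending only on the $\alpha_l$.

Now restrict to $C_0$, where $\mathcal F^\vee=\Omega^1_{C_0}$. We get $\sum b_l\,c_1(H_l|_{C_0})=0$ in $H^1(C_0,\Omega^1_{C_0})$, as required. ∎

### 5.3. Proof of Theorem 5.1

The field $\mathbb Q_p$ has finitely many extensions of each degree. So points of bounded degree are all rational over one finite extension of $\mathbb Q_p$, and they form a nowhere dense subset of $S(\mathbb C_p)$. We may thus assume that $I$ contains points of arbitrarily large degree.

Étale maps are open on $\mathbb C_p$-points, so the operations of §1.2 are harmless. We apply Corollary 3.3 and then arrange the assumptions of §5.2.

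*Step 1. Choice of a ball.* Fix $s_0\in I$ with a fibration $f:U\to B$ as in Lemma 3.1(2), and let $C_0$ be one of its fibres. Shrink $B$ so that it is étale over $\mathbb A^{n-1}$. Extend $k$ so that all these objects are defined over $k$.

Spread out the family, a relative projective embedding, the $H_l$, the point $s_0$ and the fibration over $\mathcal O_k[1/N_0]$, for a suitable integer $N_0$. We obtain a smooth projective morphism $\mathcal Y\to\mathcal S$, and we may assume that the fibration keeps all the properties above. Let $p\nmid N_0$, fix $\overline{\mathbb Q}\subset\mathbb C_p$, and put
$$
\mathbb B=\{s\in\mathcal S(\mathfrak o):s\equiv s_0\bmod p^2\}.
$$
For $s\in\mathbb B$, the pairs $(\mathcal Y_s,\mathcal F_s)$ and $(\mathcal Y_{s_0},\mathcal F_{s_0})$ coincide modulo $p^2$. So $\mathcal Y_s$ satisfies the assumptions of §4. Denote the common special fibre by $\bar Y$ and its fibration by $\bar f:\bar U\to\bar B$.

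In Steps 2 and 3, $s$ is a point of $I\cap\mathbb B$ satisfying the assumptions of Lemma 5.3.

*Step 2. Reduction of the first integrals.* Let $L\subset K=\overline{\mathbb Q}(Y_s)$ be the field of first integrals. The special fibre defines a valuation of $K$ with residue field $\overline{\mathbb F}_p(\bar Y)$. Since $K/L$ has transcendence degree one, the residue extension has transcendence degree at most one. So there are $G_1,\dots,G_{n-1}\in L$ which are units for this valuation and have algebraically independent residues $\bar G_j$.

These functions and the components of their divisors are defined over a number field. We may therefore work on a regular model over a discrete valuation ring. There, $G_j$ is invertible outside the closure of its divisor on $Y_s$.

Each component $\Delta$ of that divisor is invariant. By Lemma 5.3 and specialization, its reduction $\bar\Delta$ has intersection number zero with the fibres of $\bar f$. As $\bar\Delta$ is effective, it is disjoint from the general fibre.

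Consequently there is a dense open set $V\subset\bar B$ such that the $G_j$ are regular along $\bar f^{-1}(V)$. The fibres of $\bar f$ are complete, so the $\bar G_j$ come from $V$. After shrinking $V$, they define a quasi-finite map $V\to\mathbb A^{n-1}$.

*Step 3. The degree of the leaves.* Let $z\in\mathcal Y_s(\mathfrak o)$ reduce into a fibre $\bar C$ of $\bar f$ above $V$. By Lemma 1.2, transported to $\mathbb C_p\simeq\mathbb C$, an invariant curve $\Gamma$ passes through $z$. The $G_j$ are constant on $\Gamma$. Hence $\bar\Gamma\cap\bar f^{-1}(V)$ lies in finitely many fibres of $\bar f$, which are disjoint and closed in $\bar Y$.

It follows that $\bar\Gamma\cap\bar C$ is open and closed in $\bar\Gamma$. The reduction of an irreducible projective curve is connected, so $\bar\Gamma$ is supported on $\bar C$. Proposition 4.1 gives
$$
\deg\Gamma=\deg\bar C=\deg C_0 .
$$
The points $z$ form a non-empty $p$-adic open set. Thus the invariant curves of degree $\deg C_0$ are Zariski dense in $Y_s$.

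*Step 4. Conclusion.* The invariant curves of degree $\deg C_0$ in the fibres of $\pi$ are parametrized by a constructible subset of a Hilbert scheme of finite type. Their union is therefore constructible. If Step 3 applied to infinitely many $s$, this union would be dense in $Y$ and would contain a dense open set. By Lemma 1.2, $\mathcal F$ would be integrable.

So, apart from finitely many exceptions, a point of $I\cap\mathbb B$ has bounded degree or has a fibre of Picard number greater than $\rho$. By Theorem 5.2, $I\cap\mathbb B$ is nowhere dense in $\mathbb B$. ∎

# Part 4. The general case

## 6. Proofs of the main theorems

### 6.1. Arbitrary rank

*Proof of Theorem 4.* Replace $X$ by an irreducible open subset on which $\mathcal F$ is not integrable. After shrinking it, there are functions $t_1,\dots,t_r$ and a basis $\partial_1,\dots,\partial_r$ of $\mathcal F$ with $\partial_it_j=\delta_{ij}$.

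Suppose that each $\partial_j$ spans an integrable foliation. By Lemma 1.2(2), its local flow $\phi_j^\tau$ is a translation in suitable Nash coordinates. Then
$$
(\tau_1,\dots,\tau_r)\longmapsto\phi_1^{\tau_1}\circ\dots\circ\phi_r^{\tau_r}(x)
$$
is a Nash parametrization of the leaf of $\mathcal F$ through $x$. All leaves of $\mathcal F$ are then algebraic, contrary to the assumption.

So some $\partial_j$ is not integrable. On the other hand, it is integrable on every fibre on which $\mathcal F$ is, since the $t_l$ with $l\neq j$ are additional first integrals.

Let $S'$ be a smooth curve whose function field is the algebraic closure of $\overline{\mathbb Q}(S)$ in $\overline{\mathbb Q}(X)$. After shrinking $S'$, it is étale over $S$, and resolution of singularities gives a family over $S'$, defined over a number field, which is birational to $(X,\partial_j)$. Almost all its fibres are birational to components of fibres of $X\to S$. Apply Theorem 5.1 to this family, discard finitely many points, and take the image in $S(\mathbb C_p)$ of the resulting open set. ∎

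### 6.2. Arbitrary base

*Proof of Theorem 2.* We may shrink $S$ so that it is smooth and all closed fibres are integrable. We may also assume that $k$ is algebraically closed.

*Step 1. The case $k=\overline{\mathbb Q}$.* We argue by induction on $\dim S$, the case of dimension zero being trivial. After shrinking $S$, choose a smooth morphism $S\to\mathbb A^1$. For each $a\in\overline{\mathbb Q}$, the induction hypothesis applied to the components of $S_a$ shows that $\mathcal F$ is integrable on $X_a$. Since $\overline{\mathbb Q}$ is dense in $\mathbb C_p$, Theorem 4 applied to $X\to\mathbb A^1$ shows that $\mathcal F$ is integrable.

*Step 2. The general case.* The data descend to a finitely generated extension of $\overline{\mathbb Q}$, and the assumption descends with them. So we can take $k=\overline{\mathbb Q}(T)$, for a smooth variety $T$. Spread out to smooth morphisms $\mathcal X\to\mathcal S\to T$ and an involutive subbundle of $T_{\mathcal X/\mathcal S}$.

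Let $\sigma$ be a closed point of $\mathcal S$. It lies on an irreducible locally closed subvariety $M\subset\mathcal S$ which is étale over $T$. The generic point of $M$ is a closed point of $S$, so the foliation on $\mathcal X_M$ is integrable. By §1.1, its restriction to the smooth invariant subvariety $\mathcal X_\sigma$ is integrable too. Step 1 now applies to $\mathcal X\to\mathcal S$. ∎

*Proof of Theorem 1.* Apply Theorem 2 to $\partial_x+(P/Q)\cdot\partial_y$ on $\{Q\neq0\}$. By Lemma 1.2, all its complex leaves are algebraic. The general leaves are components of fibres of a fixed rational map, given by first integrals, so they have bounded degree. Every leaf lies in a limit of general leaves and satisfies the same bound. ∎

*Proof of Theorem 3.* We treat the transcendental coefficients as parameters taking algebraic values, as is done for connections in [And04] and for $q$-difference equations in [DVH, Chapter 3].

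After localizing $R$, we may assume that the model is smooth, that the foliation is a subbundle, and that it is closed under $p$-th powers at every maximal ideal of $R$. Let $s$ be a closed point of $\operatorname{Spec}(R\otimes\mathbb Q)$, and let $R'$ be the image of $R$ in the number field $\mathbb Q(s)$. The maximal ideals of $R'$ come from maximal ideals of $R$. So $\mathcal F_s$ satisfies the assumption of Conjecture F over a number field, and is therefore integrable. Theorem 2 ends the proof. ∎

### 6.3. Comparison with known results

A vector bundle with a relative flat connection defines a foliation on its total space. The leaves are algebraic exactly when the horizontal sections are. In this case Theorem 2 is the theorem of André [And04] and Hrushovski [Hru02], which our proof does not use.

For non-linear equations, Casale and Davy [CD20] study the specialization of the Galois groupoid. A comparison with the generic fibre that holds outside a countable union of subvarieties says nothing about algebraic parameters, and it is these that Theorem 2 addresses. The use of $p$-adic topology to find an algebraic parameter outside such a union follows Maulik and Poonen [MP12].

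Cases of Conjecture F itself have been obtained recently for isomonodromy foliations [LL26], for several classes of foliations of codimension one [Liu26a, Liu26b], and for vector fields with separated variables [Gra26]. Theorem 2 is not a formal consequence even of the full conjecture. An integrable fibre is closed under $p$-th powers only outside a finite set of primes, and that set may depend on the fibre. For instance, $y'=y/(1+px)$ has the algebraic solution $(1+px)^{1/p}$, while its reduction modulo $p$ has non-zero $p$-curvature.
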